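\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{examp}[thm]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathsf W}
\newcommand{\Wt}{\widetilde{\mathsf W}}
\newcommand{\Vd}{V_{\mathrm{disc}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
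\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Discrete branching laws and differential operators]{Discrete branching laws and differential operators for arbitrary unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a real reductive group $G$, and let $H$ be a reductive subgroup. We show that if the discrete part of $\pi|_H$ contains one nonzero smooth vector, then the Harish-Chandra module of $\pi$ is a direct sum of irreducible modules for $H$. Thus the analytic and the algebraic notions of discrete decomposability coincide. It follows that $\pi$ is $H$-admissible if and only if it is admissible for a maximal compact subgroup of $H$, as conjectured by Kobayashi. The criteria of {\O}rsted and Vargas for discrete series, by differential operators and by reproducing kernels, are extended to the whole unitary dual, and each of them is reduced to a single test.
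\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An irreducible unitary representation $(\pi,V)$ of a real reductive group $G$ decomposes, over a reductive subgroup $H$, as a direct integral. The restriction is called \emph{discretely decomposable} when this integral is a Hilbert sum, and \emph{$H$-admissible} when moreover the multiplicities are finite. There is a second, algebraic notion. Let $K$ and $L=K\cap H$ be maximal compact subgroups of $G$ and $H$. The restriction is \emph{algebraically discretely decomposable} when the space $V_K$ of $K$-finite vectors is a direct sum of irreducible $(\h,L)$-modules. Kobayashi showed that $L$-admissibility implies $H$-admissibility, and that the algebraic notion implies the analytic one \cite{K1,K2}. The converse statements are the subject of this paper. For admissibility, the converse is \cite[Conjecture D]{K3}, in the form recalled in \cite[Section 1.4]{K5}.

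For discrete series the converses are known. The one on admissibility is due to Duflo and Vargas \cite{DV}; see also \cite{ZL} and \cite[Section 1.4]{K5}. The other is in the paper \cite{OV} of {\O}rsted and Vargas, which is our starting point. These authors realize a discrete series of $G$ as a reproducing kernel space of sections over $G/K$. They relate $H$-admissibility to the property that all symmetry breaking operators are differential operators \cite[Theorem 4.3]{OV}. They also show that discrete decomposability holds exactly when the normal derivatives of all orders of the reproducing kernel are cusp forms on $H$ \cite[Theorem 7.1]{OV}. Their study of differential operators continues in \cite{OV2}. The proofs of the converses use that each $L$-type occurs in only finitely many discrete series of $H$. For general $\pi$ the components range over the unitary dual of $H$, where this finiteness fails.

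On the algebraic side the theory is essentially complete. Zhu and Liang \cite{ZL} proved a weak form of Kobayashi's conjecture: an \emph{algebraically} discretely decomposable restriction with finite multiplicities is $L$-admissible. Kitagawa \cite{Ki} has recently proved, for linear $G$, that Kobayashi's necessary condition on the associated variety characterizes algebraic discrete decomposability. To our knowledge, the passage from a Hilbert sum to an algebraic sum has remained open for general $\pi$.

We carry out this passage for every $\pi$ and every $H$. The main results are the following.

\smallskip
\noindent 1. If one nonzero smooth vector of $\pi$ lies in the discrete part of $\pi|_H$, then the restriction is algebraically discretely decomposable (Theorem~\ref{thm:disc}). Smoothness cannot be weakened to any finite order of differentiability (Example~\ref{ex:sharp}).

\smallskip
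\noindent 2. $H$-admissibility is equivalent to $L$-admissibility. It holds as soon as, for \emph{one} irreducible component, all symmetry breaking operators are differential operators (Theorem~\ref{thm:adm}).

\smallskip
\noindent 3. Discrete decomposability is decided by \emph{one} diagonal entry of the reproducing kernel, with no normal derivatives (Corollary~\ref{cor:kernel}).

\smallskip
We describe the idea of the proof. By Kostant's theorem on tensor products, the action of $\g$ shifts infinitesimal characters of $\h$ by elements of a lattice. One therefore expects the spectral projector attached to a coset of this lattice to commute with $\g$. This is false in the presence of continuous spectrum, where contours can be moved. For point spectrum it is a problem of spectral synthesis, and synthesis may fail even for a diagonal normal operator \cite{We}. We prove it in our case (Proposition~\ref{prop:unique}), using two features of unitary representations: their infinitesimal characters are Hermitian, and these have bounded real part once an $L$-type is fixed.

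Section~\ref{sec:prelim} fixes the setting. Sections~\ref{sec:criteria} and~\ref{sec:diff} state the main results and deduce them from Proposition~\ref{prop:key}. Sections~\ref{sec:func} and~\ref{sec:proofs} are technical and contain the proof of that proposition. Section~\ref{sec:notation} lists the notation.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a connected real reductive group in the sense of \cite{Wa}, not necessarily linear, with Cartan involution $\theta$ and maximal compact subgroup $K$. The subgroup $H$ is closed, connected and $\theta$-stable, and $L=H\cap K$. We make no assumption on ranks. Real Lie algebras are written $\g_\R,\h_\R,\dots$ and their complexifications $\g,\h,\dots$. The center of $U(\h)$ is $\z$.

We fix an irreducible unitary representation $(\pi,V)$ of $G$. Inner products are linear in the first variable. We write $V^\infty$ for the space of $G$-smooth vectors, and $\Vd$ for the closed span of the irreducible $H$-subrepresentations of $V$.

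The following results of Harish-Chandra are used freely; see \cite[Chapters 3--5]{Wa}. The space $V_K$ is a dense irreducible $U(\g)$-module of countable dimension, and it consists of analytic vectors. The closure of an irreducible $(\h,L)$-submodule of $V_K$ is an irreducible representation of $H$. A finitely generated $\z$-finite $(\h,L)$-module has finite length. Only finitely many irreducible $(\h,L)$-modules have a given infinitesimal character.

\subsection{Reproducing kernel models}\label{sub:model}
Let $(\tau,W)$ be any irreducible $K$-subrepresentation of $V$, with orthogonal projector $P_W$. The map
\[ v\mapsto f_v,\qquad f_v(x)=P_W\pi(x^{-1})v\quad(x\in G),\]
identifies $V$ with a Hilbert space of smooth sections of $G\times_\tau W\to G/K$. Its reproducing kernel is $(y,x)\mapsto P_W\pi(x^{-1}y)|_W$. For a discrete series and its lowest $K$-type this is, up to normalization, the space $H^2(G,\tau)$ of \cite{OV}. In the same way, an irreducible unitary representation $(\rho,V_\rho)$ of $H$ is realized over $H/L$ by means of any irreducible $L$-subrepresentation $Z\subset V_\rho$.

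\subsection{The center of $H$}
Let $\mathfrak a_0$ be the $(-1)$-eigenspace of $\theta$ in the center of $\h_\R$. Then $H=H'\times\exp\mathfrak a_0$, where $H'\supset L$ is closed, connected, $\theta$-stable and has compact center.

\begin{lem}\label{lem:center}
If $\Vd\neq0$, then $\exp\mathfrak a_0$ acts on $V$ by scalars.
\end{lem}
\begin{proof}
This is Mautner's argument. Let $X\in\mathfrak a_0$, and let $v\ne0$ lie in an irreducible $H$-subrepresentation, so that $v$ is an eigenvector for $\exp\R X$. If $Y\in\g_\R$ and $[X,Y]=sY$ with $s\neq0$, then
\[\|\pi(\exp Y)v-v\|=\|\pi(\exp e^{st}Y)v-v\|\quad\text{for all real }t,\]
so $\exp Y$ fixes $v$. These $Y$ generate an ideal $\g_1$ of $\g_\R$. The corresponding normal subgroup fixes $v$, hence acts trivially on $V$. Finally, $X$ belongs to the sum of $\g_1$ and the center of $\g_\R$.
\end{proof}

Thus, when $\Vd\ne0$, we may replace $H$ by $H'$ without changing $L$, $\Vd$, the multiplicities or the $\z$-finite vectors.

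\subsection{Infinitesimal characters}\label{sub:inf}
In this subsection $H$ has compact center. Choose a $\theta$-stable Cartan subalgebra $\mathfrak j_\R=\mathfrak t_\R+\mathfrak a_\R$ of $\h_\R$, with Weyl group $\W=W(\h,\mathfrak j)$. Put $E=i\mathfrak t_\R^*+\mathfrak a_\R^*$, so that $E_\C=\mathfrak j^*$. An invariant form on $\h$ gives a $\W$- and $\theta$-invariant inner product $(\cdot,\cdot)$ on $E$, which we extend bilinearly. We always write
\[\lambda=\alpha+i\beta,\qquad \bar\lambda=\alpha-i\beta\qquad(\alpha,\beta\in E),\]
and we put $\mathcal T_R=\{\lambda:|\alpha|\le R\}$. The Harish-Chandra isomorphism identifies $\z$ with the $\W$-invariants in $\C[E_\C]$, and infinitesimal characters with $\W$-orbits $\chi\subset E_\C$. For a polynomial $f$, let $f^\natural\in\z$ be its average over $\W$.

Let $\Wt$ be the finite orthogonal group generated by $\W$, $\theta$ and $-1$, and let $n_0$ be its order. Let $\Lambda\subset E$ be the sum of the weight lattice of $[\h,\h]$ and the character lattice of the connected center of $H$. It is a $\Wt$-stable lattice which contains the weights of $\mathfrak j$ in $\g$. We set
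\[\Gamma=\Wt\ltimes\Lambda,\qquad \mathcal H=\{\lambda\in E_\C:-\bar\lambda\in\Wt\lambda\}.\]
The set $\mathcal H$ is a finite union of real subspaces. A \emph{class} is an orbit of $\Gamma$ in $E_\C$. On a class $c$ the number $|\beta|$ is constant; we denote it by $|\beta_c|$. A class meets $\mathcal T_R$ in at most $N(R)$ points, where $N(R)$ does not depend on the class.

\begin{lem}\label{lem:inf}
Let $\rho$ be an irreducible unitary representation of $H$ with infinitesimal character $\W\lambda$.

a) $\lambda\in\mathcal H$.

b) For each $L$-type $\sigma$ there is a number $R_\sigma$, independent of $\rho$, such that $\lambda\in\mathcal T_{R_\sigma}$ whenever $\rho$ contains $\sigma$.
\end{lem}
\begin{proof}
The Hermitian dual of $\rho$ has infinitesimal character $\W\theta\bar\lambda$. This gives a).

For b), write $\rho$ as the Langlands quotient of the representation induced from $\xi\otimes e^{\nu}$ on a parabolic subgroup $MAN$, with $\xi$ tempered and $\re\nu$ in the open positive chamber. For $Y$ in the open chamber, some matrix coefficient of $\rho$ is asymptotic along $\exp tY$ to a nonzero multiple of $e^{t(\nu-\rho_N)(Y)}$, where $\rho_N$ is the half sum of the roots in $N$ \cite[Sections 5.3, 5.4]{Wa}. Matrix coefficients are bounded, so the choice $Y=\re\nu$ gives $|\re\nu|\le|\rho_N|$.

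Now $\xi$ embeds in a representation unitarily induced from a discrete series. Hence $\rho$ is a subquotient of a representation induced from $\xi_0\otimes e^{\nu_0}$ on a standard parabolic subgroup $M_0A_0N_0$, where $\xi_0$ is a discrete series of $M_0$ and $|\re\nu_0|=|\re\nu|$. By Frobenius reciprocity, $\xi_0$ and $\sigma$ have an $(L\cap M_0)$-type in common. This leaves finitely many $\xi_0$ \cite[Lemma 70]{HC}. Since $\lambda$ is conjugate to the sum of $\nu_0$ and the infinitesimal character of $\xi_0$, its real part is bounded.
\end{proof}

Push the direct integral decomposition of $\pi|_H$ forward by the infinitesimal character. We obtain a projection valued measure $P$ on $E_\C/\W$, which commutes with $H$ and is concentrated on $\mathcal H/\W$. On $H$-smooth vectors, $z\in\z$ acts as $\int z\,dP$. Put $P_\chi=P(\{\chi\})$ and, for a class $c$, $P_c=\sum_{\chi\subset c}P_\chi$. Only finitely many irreducible representations have a given infinitesimal character, so
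\[\Vd=\bigoplus_\chi P_\chi V\qquad\text{(Hilbert sum)}.\]
By Lemma~\ref{lem:inf}, the spectral measure $\|P(\cdot)v\|^2$ of an $L$-finite vector $v$ is concentrated on $(\mathcal H\cap\mathcal T_R)/\W$ for some $R=R(v)$.

\section{Criteria for discretely decomposable restriction}\label{sec:criteria}

\begin{thm}\label{thm:disc}
For any irreducible unitary representation $(\pi,V)$ of $G$, the following conditions are equivalent.

a) $\pi|_H$ is discretely decomposable.

b) $\Vd$ contains a nonzero vector of $V^\infty$.

c) Every vector of $V_K$ is $\z$-finite.

d) $V_K$ is a direct sum of irreducible $(\h,L)$-modules.

\noindent If they hold and $H$ has compact center, then the infinitesimal characters of all the components of $\pi|_H$ lie in one class.
\end{thm}

For discrete series, the equivalence of a), c) and d) is contained in \cite[Proposition 7.3]{OV} and its proof. The general case rests on the next result, whose proof is given in Section~\ref{sec:proofs}.

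\begin{prop}\label{prop:key}
Assume that $H$ has compact center. Let $u\in V^\infty\cap\Vd$ be $L$-finite, and let $X\in\g_\R$. Then $Xu\in\Vd$, and
\begin{equation}\label{eq:key}
\la P_cXu,w\ra=-\la P_cu,Xw\ra
\end{equation}
for every class $c$ and every $w\in V_K$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
The implications c) $\Rightarrow$ d) $\Rightarrow$ a) $\Rightarrow$ b) are known \cite{K2}. Indeed, under c) the module $V_K$ is a sum of $(\h,L)$-modules of finite length, and these are semisimple by unitarity. Taking closures of the summands in d) gives a). Finally a) says that $\Vd=V$.

Assume b). By Lemma~\ref{lem:center} we may suppose that $H$ has compact center. Let $\mathcal N$ be the space of $L$-finite vectors in $V^\infty\cap\Vd$. It is nonzero, because the projectors onto $L$-types preserve both $V^\infty$ and $\Vd$. By Proposition~\ref{prop:key} it is stable under $\g$. Choose a class $c$ with $P_c\mathcal N\neq0$. We use irreducibility as in \cite[Lemma 1.5]{K2}. By \eqref{eq:key},
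\[\mathcal M=\{w\in V_K:\ \la P_cu,w\ra=0\text{ for all }u\in\mathcal N\}\]
is a $\g$-submodule of $V_K$. It is proper since $V_K$ is dense. Hence $\mathcal M=0$.

Let $w\in V_K$, and let $z\in\z$ vanish on the finite set $c\cap\mathcal T_{R(w)}$. Then $P_czw=0$. So $zw\in\mathcal M$, that is, $zw=0$. Thus $w$ is annihilated by an ideal of finite codimension in $\z$, and its spectral measure is concentrated on $c/\W$. This proves c), and it shows that $P_c$ is the identity.
\end{proof}

We turn to the reproducing kernel. For $u\in V$ put $\varphi_u(h)=\la\pi(h)u,u\ra$, $h\in H$. When $u\in W$, this is the restriction to $H$ of a diagonal entry of the kernel of Subsection~\ref{sub:model}.

\begin{cor}\label{cor:kernel}
Let $u$ be any nonzero vector of $V^\infty$.

a) $\pi|_H$ is discretely decomposable if and only if $\varphi_u$ is a countable sum of positive definite matrix coefficients of irreducible unitary representations of $H$.

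b) Suppose that $\pi$ is a discrete series, that $u\in V_K$, and that $H$ has compact center. Then $\pi|_H$ is discretely decomposable if and only if $\varphi_u$ is a cusp form on $H$.
\end{cor}
\begin{proof}
a) The condition is clearly necessary. If $\varphi_u=\sum_j\la\rho_j(\cdot)x_j,x_j\ra$, then the closed span of $\pi(H)u$ embeds in $\bigoplus_j\rho_j$. So $u\in\Vd$, and Theorem~\ref{thm:disc} applies.

b) The function $\varphi_u$ lies in Harish-Chandra's Schwartz space of $H$ \cite[Proposition 2.2]{HHO}, and it is $L$-finite on both sides. Such a function is a cusp form if and only if it is $\z$-finite \cite[Chapter 7]{Wa}. For $z\in\z$ we have $z\varphi_u=\la\pi(\cdot)zu,u\ra$, and $zu$ lies in the closed span of $\pi(H)u$. So $z\varphi_u=0$ if and only if $zu=0$. Hence $\varphi_u$ is a cusp form exactly when $u$ is $\z$-finite. A $\z$-finite vector has finitely supported spectral measure, so it lies in $\Vd$. Now apply Theorem~\ref{thm:disc}.
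\end{proof}

Part b) shows that the infinite family of conditions in \cite[Theorem 7.1]{OV} may be replaced by one scalar entry of its first member.

\begin{examp}\label{ex:sharp}
No finite order of differentiability suffices in Theorem~\ref{thm:disc} b). Let $H=SL_2(\R)$ be diagonal in $G=H\times H$, and let $\pi$ be the outer product of two spherical unitary principal series. Then $\pi|_H$ has continuous spectrum, and it contains the discrete series $D_k^+$ of lowest weight $k$ for every even $k\geq2$ \cite{Re}. Let $\phi_k$ be the matrix coefficient of a unit lowest weight vector of $D_k^+$. For $k>2$, the operator $\pi|_H(\bar\phi_k)$ is a nonzero multiple of the projector onto the lowest weight vectors in the $D_k^+$-isotypic component. So $u=\pi|_H(\bar\phi_k)v$ is a nonzero vector of $\Vd$ for a suitable $v\in V_K$. On $a_t=\operatorname{diag}(e^t,e^{-t})$, $t\ge0$, we have $|\phi_k(a_t)|=(\cosh t)^{-k}$ and $\|\operatorname{Ad}a_t\|=e^{2t}$, while Haar measure has density $\sinh 2t$. Therefore $u$ is a $C^m$-vector for $G$ as soon as $k>2m+2$.
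\end{examp}

\section{Intertwining operators via differential operators}\label{sec:diff}

Let $(\rho,V_\rho)$ be an irreducible unitary representation of $H$, and realize $V$ and $V_\rho$ as in Subsection~\ref{sub:model}. The elements of the space $\Hom_H(V,V_\rho)$ of continuous $H$-maps are the \emph{symmetry breaking operators}. Following \cite{OV}, such an $S$ is \emph{the restriction of a differential operator} if there are finitely many $A_j\in\Hom_\C(W,Z)$ and $D_j\in U(\g)$ with
\begin{equation}\label{eq:diff}
(Sf)(h)=\sum_jA_j\big((R_{D_j}f)(h)\big)\qquad(f\in V,\ h\in H).
\end{equation}
Here $R$ denotes right differentiation. These operators form a subspace $\Diff_H(V,V_\rho)$.

The space $M_\rho=\Hom_H(V_\rho,V)$ is a Hilbert space for the operator norm, and its dimension is the multiplicity of $\rho$. Let $M^0_\rho=\Hom_{\h,L}((V_\rho)_L,V_K)$. Each element of $M_\rho^0$ is a multiple of an isometry and extends to an $H$-map, so $M_\rho^0\subset M_\rho$. The next lemma is \cite[Lemma 4.2]{OV} in our setting. It shows that $\Diff_H(V,V_\rho)$ does not depend on $W$ or $Z$.

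\begin{lem}\label{lem:diff}
An operator $S\in\Hom_H(V,V_\rho)$ lies in $\Diff_H(V,V_\rho)$ if and only if $S^*\in M_\rho^0$.
\end{lem}
\begin{proof}
Let $D\mapsto\bar D$ be the conjugation of $U(\g)$ relative to $\g_\R$. For $w\in W$ and $x\in Z$ we have
\[\la (R_Df_v)(h),w\ra=\la v,\pi(h)\bar Dw\ra,\qquad\la (Sf_v)(h),x\ra=\la v,\pi(h)S^*x\ra.\]
So \eqref{eq:diff} says that $S^*x=\sum_j\bar D_jA_j^*x$ for all $x\in Z$. Such $A_j,D_j$ exist if and only if $S^*Z\subset U(\g)W=V_K$. Since $(V_\rho)_L=U(\h)Z$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:dense}
The restriction $\pi|_H$ is discretely decomposable if and only if $\Diff_H(V,V_\rho)\neq0$ for some $\rho$. In that case $\Diff_H(V,V_\rho)$ is norm dense in $\Hom_H(V,V_\rho)$ for every $\rho$.
\end{thm}
\begin{proof}
If $M^0_\rho\neq0$, then $V_K\cap\Vd\ne0$, and Theorem~\ref{thm:disc} applies. Conversely, if $\pi|_H$ is discretely decomposable, the same theorem gives
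\begin{equation}\label{eq:alg}
V_K=\bigoplus_\rho M_\rho^0\otimes(V_\rho)_L .
\end{equation}
This space is dense in the Hilbert sum $V=\bigoplus_\rho M_\rho\otimes V_\rho$. Hence each $M_\rho^0$ is dense in $M_\rho$.
\end{proof}

\begin{thm}\label{thm:adm}
For any irreducible unitary representation $(\pi,V)$ of $G$, the following conditions are equivalent.

a) $\pi$ is $H$-admissible.

b) $\Vd\neq0$, and $\Hom_H(V,V_\rho)=\Diff_H(V,V_\rho)$ for every $\rho$.

c) For some $\rho$ we have $\Hom_H(V,V_\rho)=\Diff_H(V,V_\rho)\neq0$.

d) $\pi|_H$ is discretely decomposable, and some $\rho$ occurs in it with finite nonzero multiplicity.

e) $\pi$ is $L$-admissible.
\end{thm}

The proof uses the following algebraic fact.

\begin{lem}\label{lem:one}
Assume \eqref{eq:alg}. If $0<\dim M^0_{\rho_0}<\infty$ for one $\rho_0$, then $\dim M^0_\rho<\infty$ for every $\rho$.
\end{lem}
\begin{proof}
Let $V_0$ be the $\rho_0$-summand of \eqref{eq:alg}. It has finite length, and the projector $p_0:V_K\to V_0$ commutes with $U(\h)$ and with $U(\g)^\h$. Fix $\rho$. For $0\neq T\in M^0_\rho$ consider the map of $U(\h)$-bimodules
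\[B_T:U(\g)\to\Hom_\C((V_\rho)_L,V_0),\qquad B_T(D)=p_0DT.\]
It is nonzero because $V_K$ is irreducible. On its image $\operatorname{ad}\h$ acts locally finitely and semisimply, and $\z$ acts on the left and on the right by the infinitesimal characters of $\rho_0$ and $\rho$.

There are only finitely many irreducible bimodules with these properties; this is Harish-Chandra's finiteness theorem for complex groups (see \cite[Section 5]{BG}). Choose an $\operatorname{ad}\h$-type in each, and let $U_1\subset U(\g)$ be the sum of the corresponding isotypic components. The image of $B_T$ has an irreducible subquotient, so $B_T(U_1)\neq0$. By Hilbert's finiteness theorem for covariants, $U_1=U(\g)^\h F$ for a finite dimensional $\operatorname{ad}\h$-stable subspace $F$, which does not depend on $T$. Hence $B_T(F)\ne0$.

Therefore $T\mapsto(D\otimes x\mapsto p_0DTx)$ embeds $M_\rho^0$ in the space $\Hom_\h(F\otimes(V_\rho)_L,V_0)$. This space is finite dimensional, as both modules have finite length.
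\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adm}]
Under a), each $M^0_\rho$ is dense in the finite dimensional space $M_\rho$ by Theorem~\ref{thm:dense}. This gives b), and b) obviously gives c).

Assume c). The restriction is discretely decomposable by Theorem~\ref{thm:dense}. Evaluation at a nonzero vector of $Z$ embeds $M_\rho=M^0_\rho$ in $V_K$. A Hilbert space of countable algebraic dimension is finite dimensional, so d) holds.

Assume d). We may suppose that $H$ has compact center. By Theorem~\ref{thm:disc} and Lemma~\ref{lem:one}, \eqref{eq:alg} holds with all $M_\rho^0$ finite dimensional. From here e) is the theorem of Zhu and Liang \cite{ZL}; we include the argument. Fix an $L$-type $\sigma$. The components $\rho$ containing $\sigma$ have their infinitesimal characters in the finite set $c\cap\mathcal T_{R_\sigma}$, where $c$ is the class of Theorem~\ref{thm:disc}. So there are finitely many of them, and the isotypic component $V_K[\sigma]$ is finite dimensional. It is dense in $V[\sigma]$, which gives e).

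The implication e) $\Rightarrow$ a) is \cite[Theorem 1.2]{K1}.
\end{proof}

\begin{rmk}
The condition $\Vd\neq0$ in b) is needed, also for discrete series, and it should be understood in \cite[Theorem 4.3]{OV}. For $k\ge2$ the tensor product $D_k^+\otimes D_k^-$ for $SL_2(\R)$ has no discrete component \cite{Re}, so the second half of b) holds vacuously. Discrete decomposability is needed in d): Kobayashi gives a restriction from $SO(5,\C)$ to $SO(3,2)$ in which one discrete series has finite nonzero multiplicity and another has infinite multiplicity \cite[Section 2.5]{K4}.
\end{rmk}

The known algebraic criteria now decide the analytic questions. Let $\operatorname{AV}(V_K)\subset\g^*$ be the associated variety. Let $\operatorname{AS}_K(V_K)$ be the asymptotic $K$-support, that is, the limit cone of the set of highest weights of the $K$-types. Let $\mathfrak l_\R^\perp\subset\mathfrak k_\R^*$ be the annihilator of the Lie algebra of $L$.

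\begin{cor}
Assume that $G$ is linear.

a) $\pi|_H$ has no continuous spectrum if and only if the image of $\operatorname{AV}(V_K)$ in $\h^*$ consists of nilpotent elements.

b) $\pi$ is $H$-admissible if and only if $\operatorname{AS}_K(V_K)\cap i\operatorname{Ad}^*(K)\mathfrak l_\R^\perp=\{0\}$.
\end{cor}
\begin{proof}
The condition in a) is equivalent to algebraic discrete decomposability, by the main theorem of \cite{Ki}. The condition in b) is equivalent to $L$-admissibility \cite[Theorem 1.1]{K5}. Apply Theorems~\ref{thm:disc} and~\ref{thm:adm}.
\end{proof}

\section{Functionals attached to infinitesimal characters}\label{sec:func}

In this section and the next, $H$ has compact center and the notation is that of Subsection~\ref{sub:inf}. For $y\in E_\C$ let $\Gamma_y$ be its stabilizer in $\Gamma$. Taking linear parts embeds $\Gamma_y$ in the stabilizer of $\im y$ in $\Wt$.

\begin{dfn}
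A linear functional $m$ on $\C[E_\C]$ is \emph{elementary at $y$} if
\begin{equation}\label{eq:elem}
m(tf)=t(y)\,m(f)
\end{equation}
for every polynomial $f$ and every $\Gamma_y$-invariant polynomial $t$.
\end{dfn}

An affine function $\ell$ with $\ell(y)=0$ is a root of $\prod_{g\in\Gamma_y}(s-\ell\circ g)$. The lower coefficients of this polynomial in $s$ are invariant and vanish at $y$. So an elementary $m$ vanishes on the multiples of $\ell^{n_0}$. It is therefore a linear combination of derivatives at $y$, and it extends to holomorphic germs at $y$. Since the Taylor polynomials of an invariant germ are invariant, \eqref{eq:elem} remains true for germs. The \emph{support} of a finite sum of elementary functionals is the set of points at which its component is nonzero.

Let $F$ be a finite dimensional $\h$-module which is a sum of weight spaces with weights in $\Lambda$. We denote by $\delta:U(\h)\to\operatorname{End}F\otimes U(\h)$ the diagonal action.

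\begin{lem}\label{lem:transl}
Let $M$ be an $\h$-module with infinitesimal character $\W\lambda$, let $\xi\in F\otimes M$, and let $\eta$ be a linear functional on $F\otimes M$. Then $m(f)=\eta(\delta(f^\natural)\xi)$ is a finite sum of functionals which are elementary at the points $w\lambda+\mu$, with $w\in\W$ and $\mu$ a weight of $F$.
\end{lem}
\begin{proof}
Let $\mathcal G\subset\Gamma$ be the finite set of maps $x\mapsto wx+\mu$, and let $Y\subset E_\C\times E_\C$ be the union of their graphs. The set $Y$ is stable under $\W\times\W$. We first show:
\begin{equation}\label{eq:graph}
\text{if a polynomial $Q$ vanishes on $Y$, then }m(Q(\lambda,\cdot))=0.
\end{equation}
Suppose first that $Q=\sum_i a_i\otimes b_i\in\z\otimes\z$. Then $\sum_i\delta(b_i)(1\otimes a_i)=0$, and \eqref{eq:graph} follows. This identity is the form given in \cite[Theorem 2.5]{BG} to Kostant's theorem \cite{Ko}. It holds because, for a Verma module with generic parameter $x$, the tensor product with $F$ is a direct sum of Verma modules with parameters $x+\mu$, and because the generic Verma modules have no common annihilator.

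In general, we may average $Q$ over $\W$ in the second variable. Then $Q=\sum_k h_k(x)Q_k$, where $(h_k)$ is a basis of $\C[E_\C]$ over $\z$ and $Q_k\in\z\otimes\z$. On $Y$ we have $\sum_kh_k(wx)Q_k=0$ for all $w\in\W$. The square matrix $(h_k(wx))$ is invertible for generic $x$. So every $Q_k$ vanishes on $Y$, and the first case applies.

For a linear form $\ell$, apply \eqref{eq:graph} to the multiples of $\prod_{g\in\mathcal G}(\ell(x_1)-\ell(gx))$, where $(x,x_1)\in E_\C\times E_\C$. Letting $\ell$ vary, we see that $m$ vanishes on an ideal whose zero set is $\mathcal G\lambda$. Thus $m=\sum_{y\in\mathcal G\lambda}m_y$, where $m_y$ is a combination of derivatives at $y$.

Let $y=g_0\lambda$ with $g_0\in\mathcal G$, and let $t$ be a $\Gamma_y$-invariant polynomial. Choose $\ell$ injective on $\mathcal G\lambda$, and put
\[Q(x,x_1)=\big(t(x_1)-t(g_0x)\big)\prod_{g\in\mathcal G,\ g\lambda\neq y}\big(\ell(x_1)-\ell(gx)\big).\]
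If $g\lambda=y$, then $gg_0^{-1}\in\Gamma_y$, and the first factor vanishes on the graph of $g$. Hence $Q$ vanishes on $Y$. By \eqref{eq:graph}, $m$ vanishes on the ideal generated by $(t-t(y))s$, for a polynomial $s$ with $s(y)\neq0$. The same is then true of $m_y$. As $s$ is invertible at $y$, this is \eqref{eq:elem}.
\end{proof}

The analytic part of the argument is the following uniqueness statement.

\begin{prop}\label{prop:unique}
Let $R,\gamma>0$. Let $\nu$ be a complex Borel measure without atoms, concentrated on $\mathcal H\cap\mathcal T_R$. For each $c$ in a countable set of classes contained in $\mathcal H+\Lambda$, let $m_c$ be a finite sum of functionals which are elementary at points of $c\cap\mathcal T_R$. Assume that, for every polynomial $f$,
\[\int e^{\gamma|\beta|}\,d|\nu|+\sum_ce^{\gamma|\beta_c|}|m_c(f)|<\infty
\qquad\text{and}\qquad \nu(f)+\sum_cm_c(f)=0 .\]
Then $\nu=0$, and $m_c=0$ for every $c$.
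\end{prop}

It is essential that the mass outside $\mathcal H$ be discrete. When $E=\R$, the integrals of $f(\lambda)e^{\lambda^2}d\lambda$ over $i\R$ and over $1+i\R$ agree for every polynomial $f$.

\section{Proof of Proposition~\ref{prop:key} and Proposition~\ref{prop:unique}}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We begin with an estimate for $v\in V_K$. Let $\Omega$ be the Casimir element of $\h$, normalized so that $\Omega(\lambda)=(\lambda,\lambda)$. Since $v$ is analytic, $\|\Omega^kv\|\le C^{k+1}(2k)!$ for all $k$ \cite{Ne}. On $\mathcal T_{R(v)}$ we have $|\beta|^2\le|\Omega(\lambda)|+R(v)^2$. Hence, for some $\gamma>0$,
\begin{equation}\label{eq:exp}
\int e^{2\gamma|\beta|}\,d\la P(\cdot)v,v\ra<\infty .
\end{equation}

Fix $w\in V_K$ and a basis $(X_i)$ of $\g_\R$. Choose $\gamma$ so that \eqref{eq:exp} holds for $w$ and for all $X_iw$. For $z\in\z$ write $\delta(z)(X\otimes v)=\sum_iX_i\otimes z_iv$, with $z_i\in U(\h)$ independent of $v$. The action map $\g\otimes V^\infty\to V^\infty$ is $\h$-equivariant, so $zXu=\sum_iX_iz_iu$. Therefore
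\begin{equation}\label{eq:rel}
\la zXu,w\ra+\sum_i\la z_iu,X_iw\ra=0 .
\end{equation}
For an atom $\chi$ of $P$ and a polynomial $f$, take $z=f^\natural$ and define
\[m_\chi(f)=\la P_\chi zXu,w\ra+\sum_i\la P_\chi z_iu,X_iw\ra .\]
Let $\nu$ be the nonatomic part of $\la P(\cdot)Xu,w\ra$, lifted to a $\W$-invariant measure on $E_\C$. The vectors $z_iu$ lie in $\Vd$. Hence \eqref{eq:rel} reads
\[\nu(f)+\sum_\chi m_\chi(f)=0.\]

The functional $m_\chi$ has the form considered in Lemma~\ref{lem:transl}. Here $F=\C\oplus\g$, the module $M$ is the space of $H$-smooth vectors in $P_\chi V$, and $\xi=(P_\chi Xu,\ X\otimes P_\chi u)$. As $u$ and $Xu$ are $L$-finite, $\nu$ and the $\chi$ with $m_\chi\neq0$ are confined to $\mathcal H\cap\mathcal T_{R_0}$ for some $R_0$. Thus $m_c=\sum_{\chi\subset c}m_\chi$ is a finite sum of functionals elementary at points of $c\cap\mathcal T_R$, where $R$ is $R_0$ plus the largest length of a weight of $\g$.

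The summability required in Proposition~\ref{prop:unique} follows from \eqref{eq:exp} and the Cauchy--Schwarz inequality. For instance,
\[\sum_\chi e^{\gamma|\beta_\chi|}\,|\la P_\chi z_iu,X_iw\ra|\le\|z_iu\|\Big(\sum_\chi e^{2\gamma|\beta_\chi|}\|P_\chi X_iw\|^2\Big)^{1/2},\]
where $|\beta_\chi|$ is the value of $|\beta|$ on $\chi$. That proposition gives $m_c(1)=0$, which is \eqref{eq:key}. It also gives $\nu(1)=0$, which says that the component of $Xu$ in $\Vd^\perp$ is orthogonal to $w$. Since $w\in V_K$ is arbitrary, $Xu\in\Vd$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $n=\dim E$; the case $n=0$ is trivial. Fix $0<\varepsilon<1/n_0$ smaller than the length of every nonzero vector of $n_0^{-1}\Lambda$. Let $\mathcal S\subset\mathcal T_R$ be the union of $\supp\nu$ and the supports of all the $m_c$. We suppose $\mathcal S\neq\emptyset$ and derive a contradiction.

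\smallskip
\emph{Step 1. Clusters.} Take orthonormal coordinates $\lambda_1,\dots,\lambda_n$. Put $N=n_0N(R)$ and $r=\varepsilon/(4N\sqrt n)$. Let $\|m_c\|$ be the maximum of $|m_c|$ on the monomials of degree less than $N$ in each variable.

For $m_c\ne0$ put $p_i(s)=\prod_{y\in\supp m_c}(s-y_i)^{n_0}$. Its degree is at most $N$, and $m_c$ vanishes on the multiples of $p_i(\lambda_i)$. Let $\Delta_i$ be the union of the closed discs of radius $r$ about the roots of $p_i$. For $f$ holomorphic near $\Delta=\prod\Delta_i$, Cauchy's formula gives
\[m_c(f)=\frac1{(2\pi i)^n}\int_{\partial\Delta_1\times\dots\times\partial\Delta_n}
m_c\Big(\prod_i\frac{p_i(\zeta_i)-p_i(\lambda_i)}{\zeta_i-\lambda_i}\Big)\frac{f(\zeta)\,d\zeta}{\prod_ip_i(\zeta_i)} .\]
We have $|p_i|\ge r^N$ on $\partial\Delta_i$, and this curve has length at most $2\pi rN$.

A \emph{cluster} is a nonempty intersection $\kappa$ of $\supp m_c$ with a connected component of $\Delta$. These components have diameter less than $\varepsilon$. Let $m_\kappa$ be the sum of the components of $m_c$ at the points of $\kappa$, and choose $y_\kappa\in\kappa$. Apply the formula to the product of an entire function $f$ with the indicator function of the component. This yields
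\begin{equation}\label{eq:cluster}
|m_\kappa(f)|\le a_\kappa\sup_{|\lambda-y_\kappa|\le\varepsilon}|f(\lambda)|,\qquad a_\kappa=C(1+|\beta_c|)^{nN}\|m_c\|,
\end{equation}
with $C$ independent of $c$. Each class has at most $N(R)$ clusters. So, summing over the clusters of all classes, $\sum_\kappa a_\kappa e^{\gamma|\im y_\kappa|/2}<\infty$. We write $m=\nu+\sum_\kappa m_\kappa$.

\smallskip
\emph{Step 2. Test functions.} The function $\zeta\mapsto m(e^{(\cdot,\zeta)})$ is holomorphic for $|\im\zeta|<\gamma/2$, and its Taylor coefficients at $0$ vanish. So it vanishes identically.

Let $\mathcal O$ be the space of entire functions which are $O(e^{-|\beta|})$ on every tube $\mathcal T_{R'}$. For $f\in\mathcal O$ and $x\in E$, the integral
\[\hat f(x)=(2\pi)^{-n}\int_Ef(\alpha+i\beta)e^{-(\alpha+i\beta,x)}\,d\beta\]
does not depend on $\alpha$. Hence $\hat f$ decays faster than any exponential. By Fourier inversion $f(\lambda)=\int_E\hat f(x)e^{(\lambda,x)}dx$, absolutely and uniformly on tubes. Therefore
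\begin{equation}\label{eq:O}
m(f)=0\qquad(f\in\mathcal O).
\end{equation}
Let $\mathcal O_0\subset\mathcal O$ consist of the products of $e^{(\lambda,\lambda)}$ with polynomials. It is dense in the entire functions for locally uniform convergence.

\smallskip
\emph{Step 3. Bounded pieces.} For a bounded Borel set $A\subset E_\C$ put
\[m_A=\nu|_A+\sum_{y_\kappa\in A}m_\kappa.\]
We claim:
\begin{equation}\label{eq:bounded}
\text{if $m_A$ vanishes on $\mathcal O_0$, then $\nu|_A=0$ and $A$ contains no $y_\kappa$.}
\end{equation}
By density and \eqref{eq:cluster}, $m_A$ vanishes on all entire functions. For $x$ in the lattice dual to $\Lambda$ put
\[T_x(\lambda)=\sum_{g\in\Wt}e^{2\pi i(g\lambda,x)} .\]
These functions span the $\Wt$-invariant regular functions on the algebraic torus $E_\C/\Lambda$. So finitely many of them form a map $T:E_\C\to\C^k$ whose nonempty fibers are exactly the classes. Since $\overline{T_x(\lambda)}=T_x(-\bar\lambda)$, the map $T$ is \emph{real} on $\mathcal H+\Lambda$.

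We now argue as in Bishop's form of the Stone--Weierstrass theorem \cite{Bi}. For an entire function $f$ and a polynomial $p$ on $\C^k$, \eqref{eq:elem} gives $m_\kappa(p(T)f)=p(T(y_\kappa))m_\kappa(f)$. Hence the measure
\[T_*(f\nu|_A)+\sum_{y_\kappa\in A}m_\kappa(f)\,\delta_{T(y_\kappa)}\]
on $\R^k$, which has compact support, has vanishing moments. So it is zero. The first term has no atoms, because a class meets $A$ in a finite set. Therefore the two terms vanish separately.

From the second term, for each class the finite sum of the $m_\kappa$ in that class with $y_\kappa\in A$ is zero. These $m_\kappa$ are nonzero and have disjoint supports, so there are none. For the first term, write $\nu|_A=h\,|\nu|_A|$ with $|h|=1$, and disintegrate $|\nu|_A|$ over $T$ into probability measures $\nu_t$. For almost all $t$, the measure $\nu_t$ has finite support and $\int fh\,d\nu_t=0$ for all monomials $f$. This is impossible unless $\nu|_A=0$. We have shown \eqref{eq:bounded}.

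If $\mathcal S$ is bounded, \eqref{eq:O} and \eqref{eq:bounded} already give a contradiction. The remaining steps isolate a bounded piece of $m$ when $\mathcal S$ is unbounded.

\smallskip
\emph{Step 4. A direction at infinity.} Let $\mathcal E$ be the finite set of fixed subspaces in $E$ of subgroups of $\Wt$. It contains $0$ and $E$, and it is closed under intersection. For $E'\in\mathcal E$ put
\[d_{E'}(\beta)=\min\{\dist(\beta,E_1):E_1\in\mathcal E,\ E_1\not\supset E'\},\qquad d_0=\infty .\]
Choose $E'$ maximal among the members of $\mathcal E$ for which $y\mapsto d_{E'}(\im y)$ is unbounded on $\mathcal S$; the subspace $0$ counts as such. Write $d=d_{E'}$. Write $\lambda=\lambda'+\lambda''$ for the decomposition along $E'_\C$ and its orthogonal complement, and likewise for $\alpha$ and $\beta$. We claim that there are $B\ge1$ and $D_0$ such that
\begin{equation}\label{eq:gap}
\alpha+i\beta\in\mathcal S,\quad d(\beta)\ge B\quad\Longrightarrow\quad|\beta''|\le D_0 .
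\end{equation}
Otherwise there is a sequence in $\mathcal S$ with $d(\beta_k)\to\infty$ and $|\beta_k''|\to\infty$. Passing to a subsequence, the distance from $\beta_k$ to each member of $\mathcal E$ is either bounded or tends to infinity. Let $E_2$ be the intersection of the members at bounded distance. They all contain $E'$, and $\dist(\beta_k,E_2)$ is bounded, so $E_2\supsetneq E'$. Also $d_{E_2}(\beta_k)\to\infty$. This contradicts maximality and proves \eqref{eq:gap}.

If $E'=0$, then \eqref{eq:gap} says that $\mathcal S$ is bounded. So we may assume $E'\neq0$, and then $d$ is a $1$-Lipschitz function. We need two further facts.

(i) \emph{On the part of $\mathcal S$ where $d(\beta)>0$, the vector $\alpha'$ takes finitely many values, and $\alpha'=0$ at the points of $\supp\nu$.} When $d(\beta)>0$, the stabilizer of $\beta$ in $\Wt$ fixes $E'$ pointwise. Write the point as $(\alpha_1+i\beta)+\mu$, with $\alpha_1+i\beta\in\mathcal H$ and $\mu\in\Lambda$; on $\supp\nu$ we can take $\mu=0$. Some element of $\Wt$ fixes $\beta$ and sends $\alpha_1$ to $-\alpha_1$. Hence $\alpha_1\perp E'$ and $\alpha'=\mu'$. The projection onto $E'$ is the average over a subgroup of $\Wt$, so $\mu'\in n_0^{-1}\Lambda$. Since $|\alpha'|\le R$, (i) follows.

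(ii) \emph{If $d(\im y_\kappa)\ge1$, then $y'=y_\kappa'$ for all $y\in\kappa$, and for entire $\psi$ and $f$,}
\begin{equation}\label{eq:ss}
m_\kappa\big(\psi(\lambda')f\big)=\psi(y_\kappa')\,m_\kappa(f).
\end{equation}
Write $y=gy_\kappa+\mu$ with $g\in\Wt$ and $\mu\in\Lambda$. Then $g$ moves $\im y_\kappa$ by at most $\varepsilon$. Averaging over the powers of $g$, we see that $\im y_\kappa$ is within $n_0\varepsilon<1$ of the fixed space of $g$. So $g$ fixes $E'$ pointwise, and $y'-y_\kappa'=\mu'$. This vector of $n_0^{-1}\Lambda$ has length at most $\varepsilon$, so it is zero. Moreover $d(\im y)>0$, so the linear parts of $\Gamma_y$ fix $E'$ pointwise. As $\Gamma_y$ fixes $y$, the map $\lambda\mapsto\lambda'$ is $\Gamma_y$-invariant. Now \eqref{eq:ss} follows from \eqref{eq:elem}.

By (i) we may enlarge $B$ so that every value of $\alpha'$ taken on $\mathcal S\cap\{d\ge B\}$ is taken at points of $\mathcal S$ with $d$ arbitrarily large. Among these values let $a$ be one of maximal length.

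\smallskip
\emph{Step 5. Localization.} For $b\in E'$ define the quadratic polynomial
\[q_b(\lambda)=(\lambda'-a-ib,\ \lambda'+3a-ib).\]
A direct computation gives
\begin{equation}\label{eq:q}
\re q_b(\lambda)=2(|\alpha'|^2-|a|^2)-|\lambda'-a-ib|^2 .
\end{equation}
In particular $\re q_b\le C_1-|\beta'-b|^2$ on $\mathcal T_{R+1}$, where $C_1=2(R+1)^2$.

Next we construct a cutoff in the variable $\lambda''$. Let $\phi(\lambda)=e^{s(\lambda'',\lambda'')}$. This function is bounded on every tube. Choose $s>0$ so small that $|\phi-1|\le1/10$ on $\mathcal T_{R+1}\cap\{|\beta''|\le D_0+1\}$. Then choose $D_1>D_0+1$ so that $|\phi|\le1/10$ on $\mathcal T_{R+1}\cap\{|\beta''|\ge D_1\}$. The polynomials
\[Q_k(t)=\sum_{l=k}^{2k-1}\binom{2k-1}{l}t^l(1-t)^{2k-1-l}\]
satisfy $Q_k(t)+Q_k(1-t)=1$ and $|Q_k(t)|\le(1+2|t|)^{2k}$, and $|Q_k(t)|\le2^{-k}$ for $|t|\le1/10$. Fix an integer $k_0$ with $2^{-k_0}\le e^{-C_1-1}$, and put $\Phi_j=Q_{k_0j}\circ\phi$. There is a constant $C_2>0$ such that, on $\mathcal T_{R+1}$ and for all $j\geq1$,
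\begin{equation}\label{eq:Phi}
\begin{aligned}
|\Phi_j-1|&\le e^{-(C_1+1)j}&&\text{if }|\beta''|\le D_0+1,\\
|\Phi_j|&\le e^{-(C_1+1)j}&&\text{if }|\beta''|\ge D_1,\\
|\Phi_j|&\le e^{C_2j}&&\text{everywhere.}
\end{aligned}
\end{equation}
Put $D=(C_1+C_2+1)^{1/2}$. Only now do we choose a point $y_0=\alpha_0+i\beta_0\in\mathcal S$, with
\[\alpha_0'=a,\qquad d(\beta_0)\ge B+D+D_0+D_1+3 .\]
Consider the bounded open set
\[A=\{\lambda:\ |\alpha|<R+1,\ |\beta'-\beta_0'|<D+2,\ |\beta''|<D_1+1\}.\]
It contains the closed $\varepsilon$-ball about $y_0$. On $A$ we have $d(\beta)\ge B$. Therefore
\begin{equation}\label{eq:onA}
|\beta''|\le D_0\quad\text{and}\quad|\alpha'|\le|a|\qquad\text{on }\mathcal S\cap A .
\end{equation}

Let $b\in E'$ with $|b-\beta_0'|\le1$, let $y\in\mathcal S$, and let $|\lambda-y|\le\varepsilon$. If $y\in A$, then \eqref{eq:onA} and the first line of \eqref{eq:Phi} give
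\[|e^{jq_b(\lambda)}(\Phi_j(\lambda)-1)|\le e^{-j}.\]
If $y\notin A$, then $\lambda$ satisfies $|\beta''|\ge D_1$ or $|\beta'-b|\ge D$. The second or the third line of \eqref{eq:Phi}, respectively, gives
\[|e^{jq_b(\lambda)}\Phi_j(\lambda)|\le e^{-j}.\]
For $f\in\mathcal O_0$ the function $e^{jq_b}\Phi_jf$ lies in $\mathcal O$, so $m$ vanishes on it. With \eqref{eq:cluster}, the two estimates show that $m_A(e^{jq_b}f)=O(e^{-j})$. By \eqref{eq:ss} this means
\begin{equation}\label{eq:local}
\int_Ae^{jq_b}f\,d\nu+\sum_{y_\kappa\in A}e^{jq_b(y_\kappa)}m_\kappa(f)=O(e^{-j}),
\end{equation}
uniformly for $|b-\beta_0'|\le1$.

\smallskip
\emph{Step 6. Conclusion.} Suppose first that $a\neq0$. By (i), $y_0\notin\supp\nu$. So $y_0$ belongs to a cluster $\kappa_0$, and by (ii) the point $y_{\kappa_0}$ lies in
\[A_1=\{\lambda\in A:\lambda'=y_0'\}.\]
Take $b=\beta_0'$. By \eqref{eq:q} and \eqref{eq:onA} we have $|e^{jq_b}|\le e^{-j|\lambda'-y_0'|^2}$ on $\mathcal S\cap A$, and $q_b=0$ on $A_1$. Let $j\to\infty$ in \eqref{eq:local}. Dominated convergence gives $m_{A_1}(f)=0$ for all $f\in\mathcal O_0$. This contradicts \eqref{eq:bounded}.

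Suppose now that $a=0$. Then $\alpha'=0$ and $q_b=-|\beta'-b|^2$ on $\mathcal S\cap A$. For $f\in\mathcal O_0$, let $\omega_f$ be the image under $\lambda\mapsto\beta'$ of the finite measure $f\nu|_A+\sum_{y_\kappa\in A}m_\kappa(f)\delta_{y_\kappa}$. By \eqref{eq:local},
\[(j/\pi)^{\dim E'/2}\int_{E'}e^{-j|x-b|^2}\,d\omega_f(x)\longrightarrow0\]
uniformly for $|b-\beta_0'|\le1$. The Gaussians form an approximate identity, so $\omega_f$ vanishes on the open ball $|x-\beta_0'|<1$. Hence $m_{A_2}$ vanishes on $\mathcal O_0$, where
\[A_2=\{\lambda\in A:|\beta'-\beta_0'|<1\}.\]
By \eqref{eq:bounded}, the open set $A_2$ misses $\supp\nu$ and contains no $y_\kappa$. But it contains the closed $\varepsilon$-ball about the point $y_0\in\mathcal S$. This contradiction completes the proof.
\end{proof}

\section{Notation}\label{sec:notation}

\noindent
- $V^\infty$, $V_K$, $\Vd$: the smooth vectors for $G$, the $K$-finite vectors, the discrete part for $H$.\\
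- $\z$: the center of $U(\h)$. $V[\sigma]$: the isotypic component of the $L$-type $\sigma$.\\
- $(\tau,W)$, $Z$, $f_v$: the reproducing kernel models (Subsection~\ref{sub:model}).\\
- $E$, $\W$, $\Wt$, $n_0$, $\Lambda$, $\Gamma$, $\mathcal H$, $\mathcal T_R$, $f^\natural$, classes: Subsection~\ref{sub:inf}.\\
- $P$, $P_\chi$, $P_c$: the spectral measure of $\z$ and its values on an infinitesimal character and on a class.\\
- $\Diff_H$, $M_\rho$, $M^0_\rho$: Section~\ref{sec:diff}.

\end{document}
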